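\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\ZFA}{\mathsf{ZFA}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\ACWO}{\mathsf{AC}_{\mathsf{WO}}}
\newcommand{\DC}{\mathsf{DC}}
\newcommand{\NDS}{\mathsf{NDS}}
\newcommand{\WF}{\mathsf{WF}}
\newcommand{\FAC}{\mathsf{FAC}}
\newcommand{\HS}{\mathsf{HS}}
\newcommand{\Ord}{\mathsf{Ord}}
\newcommand{\cG}{\mathscr G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fN}{\mathfrak N}
\newcommand{\PP}{\mathbb P}
\newcommand{\power}{\mathcal P}
\newcommand{\res}{\mathbin{\upharpoonright}}
\DeclareMathOperator{\fix}{fix}
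\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rng}{rng}

\title{Well-Foundedness of the Cardinals Implies Dependent Choice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Jech and Karagila constructed models of $\ZF$ in which a given partial order embeds into the cardinals. We show that many such embeddings follow from a failure of choice alone. We deduce in $\ZF$ that countable choice holds if there is no infinite decreasing sequence of cardinals, and that $\DC$ holds if every non-empty set of cardinals has a minimal member. If all antichains of cardinals are finite, then there is no decreasing sequence either. Each of these three hypotheses implies choice for well-ordered families, unless there is a measurable cardinal. The ordering by surjections behaves differently. We compute it completely in a family of symmetric extensions. In one of them it is well-founded and has only finite antichains, although there is an infinite Dedekind-finite set of reals.
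\end{abstract}
\maketitle

\section{Introduction}

By Hartogs' theorem, a failure of the axiom of choice always produces two incomparable cardinals. In specially built models much more happens. Jech \cite{Jech66} and Takahashi \cite{Takahashi} showed that any given partial order can be embedded into the cardinals, and Karagila \cite{Karagila14} did this while preserving $\DC_\kappa$. Further embedding theorems appear in \cite{Karagila19} and \cite{ShenZhou}. These results leave open how much of this complexity is present in \emph{every} model where choice fails.

Two test questions are discussed in \cite{Karagila14}. The first, an old problem recorded by Banaschewski and Moore \cite{BM}, asks whether the axiom of choice follows from the principle $\NDS$, which says that there is no infinite decreasing sequence of cardinals. The second, due to Feldman and Orhon \cite{FO}, asks the same about the principle $\FAC$, which says that every antichain of cardinals is finite.

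Most of the published work shows that these principles do not follow from weak forms of choice. Neither follows from $\DC_\kappa$ \cite{Karagila14}, and Howard and Tachtsis \cite{HT} proved that in $\ZFA$ even choice for linearly ordered families does not give $\NDS$. In the other direction, $\NDS$ rules out infinite Dedekind-finite sets by a theorem of Tarski \cite{Tarski}. To our knowledge neither principle was known to imply countable choice. Blass and Kulshreshtha \cite{BK} distinguish four ways of saying that the cardinals are well-founded. They prove that three of them are equivalent if countable choice is added as a hypothesis, and that all four are equivalent if $\DC$ is added. They obtain choice for well-ordered families from a stronger principle, which involves surjections and implies the dual Cantor--Bernstein theorem.

We prove that the usual ordering already has this kind of strength.

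\begin{theorem*}[$\ZF$]\leavevmode
\begin{enumerate}
\item $\FAC$ implies $\NDS$, and $\NDS$ implies countable choice.
\item If every non-empty set of cardinals has a minimal member, then $\DC$ holds.
\item Assume $\NDS$. Then either every well-ordered family of non-empty sets has a choice function, or the least length of a family without one is a measurable cardinal.
\end{enumerate}
\end{theorem*}

The proofs, in Sections~3 and~4, give embedding theorems which use no forcing. If countable choice fails then the real line embeds into the cardinals; Tarski \cite{Tarski} obtained such a chain from an infinite Dedekind-finite set. If $\AC_\kappa$ first fails at an uncountable $\kappa$ and there is no inner model with a measurable cardinal, then every partial order of size $\kappa$ embeds. The idea of repeating the members of a set according to a rapidly growing sequence of Hartogs numbers comes from Pincus' proof that the Partition Principle implies choice for well-ordered families (see \cite{Pelc} and \cite{Higasikawa}). We apply it to approximations of a missing choice function, so that an injection in the wrong direction gives a rule for improving the approximations.

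In Section~5 we turn to the ordering $\leq^*$ given by surjections. For every countable partial order with a maximum we construct a model into which it embeds, and we determine the order $\leq^*$ on all the cardinals of that model. It follows that the surjective versions of our hypotheses do not even imply that Dedekind-finite sets of reals are finite. In Section~6 we use this to decide which of the principles of \cite{BK} imply countable choice.

We do not address whether $\NDS$ or $\FAC$ implies the full axiom of choice. We also do not know whether the second alternative in (3) can occur, although we show in Section~6 that it never occurs in a permutation model.

\section{Basic Definitions}

We work in $\ZF$, with cardinals defined by Scott's trick. An \textbf{aleph} is an infinite initial ordinal. We write $|X|\leq|Y|$ if $X$ injects into $Y$, and $|X|\leq^*|Y|$ if some subset of $Y$ maps onto $X$. If $|X|\leq^*|Y|\leq^*|X|$ we write $X\equiv^*Y$. The \textbf{Hartogs number} $\aleph(X)$ is the least ordinal which does not inject into $X$. We consider the following principles.
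\begin{itemize}
\item $\NDS$: there is no sequence of sets $X_0\supseteq X_1\supseteq\cdots$ such that $|X_{n+1}|<|X_n|$ for all $n<\omega$.
\item $\WF$: every non-empty set of cardinals has a $\leq$-minimal member.
\item $\FAC$: every set of pairwise $\leq$-incomparable cardinals is finite.
\end{itemize}
Replacing $\leq$ by $\leq^*$ in the last two gives $\WF^*$ and $\FAC^*$. Here $\mathfrak m$ is minimal in a set if $\mathfrak n\leq^*\mathfrak m$ implies $\mathfrak m\leq^*\mathfrak n$ for all $\mathfrak n$ in that set.

For an ordinal $\kappa$, $\AC_\kappa$ says that every $\kappa$-sequence of non-empty sets has a choice function, and $\ACWO$ says that this holds for all $\kappa$. We use $\DC$ in the following form: every non-empty tree of finite sequences with no maximal nodes has an infinite branch. Recall that $\ACWO$ implies $\DC$, by a theorem of Jensen, and that $\DC$ implies $\AC_\omega$ (see \cite[Chapter~8]{Jech73}).

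Our version of $\NDS$ is formally weaker than the one in \cite{HT}, since the sets are required to be nested. Under $\AC_\omega$ it excludes all decreasing sequences of cardinals. Indeed, given such a sequence, we can choose representatives $Y_n$ and injections $Y_{n+1}\to Y_n$, and take the resulting images of the $Y_n$ in $Y_0$.

An uncountable aleph $\kappa$ is \textbf{measurable} if it carries a non-principal $\kappa$-complete ultrafilter $U$. In that case it is also measurable in $L[U]$, which is a model of $\ZFC$. The following theorem from \cite{Solovay} (see also \cite[Chapter~22]{Jech03}) is needed only for part (2) of Theorem~\ref{thm:kappa}.

\begin{theorem*}[Solovay]
Assume $\ZFC$. Let $\kappa$ be an uncountable cardinal, and $J$ a proper $\kappa$-complete ideal on $\kappa$ containing all singletons. If there is no family of $\kappa$ sets outside $J$ whose pairwise intersections are in $J$, then $\kappa$ is measurable in an inner model of $\ZFC$.
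\end{theorem*}

For symmetric extensions we follow \cite[Chapter~15]{Jech03}. Let $\fM$ be a countable transitive model of $\ZFC$, and let $\cG\in\fM$ be a group of permutations of a set $I$ which acts on a forcing $\PP$, and hence on the $\PP$-names. For $E\subseteq I$ let $\fix(E)$ be the pointwise stabilizer of $E$. A finite set $E$ is a \textbf{support} of a name $\dot x$ if $\pi\dot x=\dot x$ for all $\pi\in\fix(E)$. The class $\HS$ consists of the names which hereditarily have finite supports. If $G$ is $\PP$-generic over $\fM$, then $\fN=\{\dot x^G\mid\dot x\in\HS\}$ is a transitive model of $\ZF$ between $\fM$ and $\fM[G]$.

We say that $E$ supports $x\in\fN$ if it supports some name for $x$ in $\HS$. The symmetry lemma states that $p\Vdash\varphi(\dot x)$ if and only if $\pi p\Vdash\varphi(\pi\dot x)$. It implies that a set which is definable in $\fN$ from parameters supported by $E$ is itself supported by $E$.

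\section{Embedding Orders Without Forcing}

Let $T$ be a non-empty set. We define by recursion on $\xi\in\Ord$
\[\mu_\xi=\omega\cup\sup_{\eta<\xi}\lambda_\eta,\qquad\lambda_\xi=\aleph(T\times\mu_\xi).\]
Since $\lambda_\xi>\mu_\xi$, the $\lambda_\xi$ are infinite and strictly increasing. A \textbf{weight} on $T$ is a function $w\colon T\to\Ord$. To each weight we associate the set
\[D_w=\{(t,\alpha)\mid t\in T,\ \alpha<\lambda_{w(t)}\}.\]
Every $D_w$ contains $T\times\omega$. If $v\leq w$ pointwise then $D_v\subseteq D_w$. The next lemma is a partial converse.

\begin{lemma}\label{lem:weights}
If $|D_v|\leq|D_w|$, then there is $F\colon T\to T$ such that $w(F(t))\geq v(t)$ for all $t\in T$.
\end{lemma}
\begin{proof}
Fix an injection $f\colon D_v\to D_w$. Let $t\in T$ and $\xi=v(t)$. The set $\{(t',\beta)\in D_w\mid w(t')<\xi\}$ is contained in $T\times\mu_\xi$, so $\lambda_\xi$ does not inject into it. Hence there is a least $\alpha<\lambda_\xi$ such that $f(t,\alpha)$ lies outside this set. Let $F(t)$ be the first coordinate of $f(t,\alpha)$.
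\end{proof}

\begin{theorem}\label{thm:omega}
If $\AC_\omega$ fails, then there is a family of Dedekind-infinite sets $X_r$, indexed by the positive reals, such that $X_r\subseteq X_s$ and $|X_r|<|X_s|$ whenever $r<s$. In particular, $\NDS$ implies $\AC_\omega$.
\end{theorem}
\begin{proof}
Let $\langle A_n\mid n<\omega\rangle$ be a sequence of non-empty sets with no choice function, and let $T=\bigcup_{n<\omega}\prod_{i<n}A_i$. Define
\[w_r(t)=\lfloor r\cdot\dom t\rfloor,\qquad X_r=D_{w_r}.\]
If $r<s$ then $X_r\subseteq X_s$. Suppose that also $|X_s|\leq|X_r|$. By Lemma~\ref{lem:weights} there is $F\colon T\to T$ with $w_r(F(t))\geq w_s(t)$ for all $t$. Fix $k<\omega$ with $(s-r)k\geq1$. If $\dom t\geq k$ then $w_s(t)>w_r(t)$, and therefore $\dom F(t)>\dom t$.

Take $t_0\in T$ with domain $k$, and let $t_{j+1}=F(t_j)$. Then $\dom t_j\geq j$ for all $j$. So $n\mapsto t_{n+1}(n)$ is a choice function, a contradiction.

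Finally, the sets $X_{1/(n+1)}$ witness the failure of $\NDS$.
\end{proof}

To obtain $\DC$ we replace lengths by ranks, and iterate $F$ transfinitely.

\begin{theorem}\label{thm:DC}
$\WF$ implies $\DC$. Moreover, $\WF$ is equivalent to $\NDS+\DC$.
\end{theorem}
\begin{proof}
Suppose that $S$ is a non-empty tree of finite sequences with no maximal nodes and no infinite branch. Let $T$ be the set of all injections from ordinals into $S$. It is a set because the domains are below $\aleph(S)$.

Fix $t\in T$. Every non-empty subset of $\rng t$ has a $\subseteq$-maximal member, as otherwise the well-ordering of $\rng t$ could be used to define an infinite branch. So the formula
\[w_s(t)=\sup\{w_{s'}(t)+1\mid s'\in\rng t,\ s\subsetneq s'\}\]
defines $w_s(t)$ by recursion for $s\in\rng t$, and then defines it for all $s\in S$. These weights have the following properties, the second being proved by induction along the same recursion.
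\begin{enumerate}
\item If $s\subsetneq s'$ then $w_{s'}(t)\leq w_s(t)$, and the inequality is strict when $s'\in\rng t$.
\item If $\rng t\subseteq\rng t'$ then $w_s(t)\leq w_s(t')$.
\end{enumerate}

We claim that $|D_{w_{s'}}|<|D_{w_s}|$ whenever $s\subsetneq s'$. By (1) we have $D_{w_{s'}}\subseteq D_{w_s}$. If the claim fails, Lemma~\ref{lem:weights} gives $F\colon T\to T$ with $w_{s'}(F(t))\geq w_s(t)$ for all $t$. We define $t_\xi\in T$ for every ordinal $\xi$. Let $t_0=\langle s'\rangle$. Let $t_{\xi+1}$ be $t_\xi$ followed by those terms of $F(t_\xi)$ which do not occur in $t_\xi$, in their original order. At limit stages take unions. By (2) and (1),
\[w_{s'}(t_{\xi+1})\geq w_{s'}(F(t_\xi))\geq w_s(t_\xi)>w_{s'}(t_\xi).\]
Thus $t_{\xi+1}$ is always a proper extension of $t_\xi$, and $\dom t_\xi\geq\xi$ for all $\xi$. This is impossible for $\xi=\aleph(S)$, and the claim follows.

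Since $S$ has no maximal nodes, $\{|D_{w_s}|\mid s\in S\}$ has no minimal member. So $\WF$ implies $\DC$, and it clearly implies $\NDS$. Conversely, under $\DC$ a counterexample to $\WF$ contains a decreasing sequence of cardinals. As noted in Section~2, this contradicts $\NDS$.
\end{proof}

For longer families we use weights which differ by at most one. Given $h\colon T\to\Ord$, we call a set of ordinals $S$ \textbf{$h$-small} if there is $F\colon T\to T$ such that $h(F(t))>h(t)$ whenever $h(t)\in S$. We say that $\power(Z)$ \textbf{embeds into the cardinals} if there is a family $\langle X_Q\mid Q\subseteq Z\rangle$ such that
\[Q\subseteq Q'\iff X_Q\subseteq X_{Q'}\iff|X_Q|\leq|X_{Q'}|.\]
In that case every partial ordering of $Z$ embeds into the cardinals, since we may identify each point with the set of points below or equal to it. If $\power(\omega)$ embeds, then the sets $X_{\omega\setminus n}$ show that $\NDS$ fails.

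\begin{lemma}\label{lem:small}
Suppose that $h\colon T\to\Ord$, and that $\langle S_z\mid z\in Z\rangle$ are pairwise disjoint sets of ordinals, none of which is $h$-small. Then $\power(Z)$ embeds into the cardinals.
\end{lemma}
\begin{proof}
For $Q\subseteq Z$ let $X_Q=D_{w_Q}$, where
\[w_Q(t)=\begin{cases}2\cdot h(t)+1&\text{if }h(t)\in\bigcup_{z\in Q}S_z,\\ 2\cdot h(t)&\text{otherwise.}\end{cases}\]
The operations are those of ordinal arithmetic, so $\beta<\alpha$ implies $2\cdot\beta+1<2\cdot\alpha$. Clearly $Q\subseteq Q'$ implies $X_Q\subseteq X_{Q'}$.

Suppose that $|X_Q|\leq|X_{Q'}|$ and $z\in Q\setminus Q'$, and take $F$ from Lemma~\ref{lem:weights}. If $h(t)=\alpha\in S_z$, then $w_{Q'}(F(t))\geq2\cdot\alpha+1$. But $w_{Q'}(t')\leq2\cdot\alpha$ whenever $h(t')\leq\alpha$, so $h(F(t))>\alpha$. This shows that $S_z$ is $h$-small, a contradiction.
\end{proof}

\begin{theorem}\label{thm:kappa}
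Suppose that $\kappa$ is the least ordinal for which $\AC_\kappa$ fails, and that $\kappa>\omega$.
\begin{enumerate}
\item If $\kappa$ is not measurable, then $\power(\omega)$ embeds into the cardinals.
\item If $\kappa$ is not measurable in any inner model of $\ZFC$, then $\power(\kappa)$ embeds into the cardinals.
\end{enumerate}
\end{theorem}
\begin{proof}
By minimality $\kappa$ is an aleph. Let $\langle A_\alpha\mid\alpha<\kappa\rangle$ witness the failure of $\AC_\kappa$. Let
\[T=\bigcup_{\alpha<\kappa}\prod_{\beta<\alpha}A_\beta,\qquad h(t)=\dom t.\]
Again by minimality, $h$ maps $T$ onto $\kappa$. Let $J$ be the set of $h$-small subsets of $\kappa$. We check that $J$ is a proper $\kappa$-complete ideal containing all singletons.

It is closed under subsets, and a constant function witnesses that a singleton is small. Suppose that $\gamma<\kappa$ and $S_i\in J$ for $i<\gamma$. Use $\AC_\gamma$ to choose witnesses $F_i$. Let $F(t)=F_i(t)$ for the least $i$ with $h(t)\in S_i$, and let $F(t)=t$ if there is no such $i$. Then $F$ witnesses that $\bigcup_{i<\gamma}S_i\in J$. Finally, if some $F$ witnessed $\kappa\in J$, then the recursion
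\[c(\alpha)=F(c\res\alpha)(\alpha)\]
would define a choice function for the whole sequence.

(1) Every $S\subseteq\kappa$ outside $J$ can be split into two sets outside $J$. Otherwise $\{Y\subseteq\kappa\mid S\setminus Y\in J\}$ would be a non-principal $\kappa$-complete ultrafilter. So for each $n$ there is an $n$-tuple of pairwise disjoint sets outside $J$. By $\AC_\omega$ we choose one for each $n$. The chosen sets generate a countable Boolean algebra $\mathcal B\subseteq\power(\kappa)$ which is infinite modulo $J$.

Call $Y\in\mathcal B$ large if it has infinitely many subsets in $\mathcal B$ which are distinct modulo $J$. A large set can be split into two members of $\mathcal B\setminus J$, and at least one of them is again large. Starting from $Y_0=\kappa$, we use an enumeration of $\mathcal B$ to split each $Y_n$ into a set $S_n\notin J$ and a large set $Y_{n+1}$. Lemma~\ref{lem:small} applies to the sets $S_n$.

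(2) We apply Solovay's theorem in $L[J]$ to the ideal $J\cap L[J]$. It gives sets $Y_\alpha\notin J$, for $\alpha<\kappa$, whose pairwise intersections are in $J$. The sets $S_\alpha=Y_\alpha\setminus\bigcup_{\beta<\alpha}Y_\beta$ are pairwise disjoint, and by $\kappa$-completeness they are not in $J$. Again Lemma~\ref{lem:small} applies.
\end{proof}

For example, suppose that there is no inner model with a measurable cardinal, $\kappa>\omega$, and $\DC_\lambda$ holds for all $\lambda<\kappa$ while $\AC_\kappa$ fails. Then every partial order of size at most $\kappa$ embeds into the cardinals under $\leq$, no matter how the model was obtained. Theorems~\ref{thm:omega} and~\ref{thm:kappa} also give the following.

\begin{cor}\label{cor:ACWO}
Assume $\NDS$. If $\ACWO$ fails, then the least $\kappa$ for which $\AC_\kappa$ fails is measurable. So if there are no measurable cardinals, then $\ACWO$, $\DC$ and $\WF$ all hold.\qed
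\end{cor}

In particular, a model which separates $\NDS$ from $\WF$ must have an inner model with a measurable cardinal.

\section{Antichains of Cardinals}

We now turn a decreasing sequence into an antichain by adding larger and larger alephs to its terms, in the spirit of Hartogs' theorem and of \cite{FO}. For this the terms must absorb their well-orderable subsets. An arbitrary decreasing sequence need not have this property, but Theorem~\ref{thm:omega} lets us find one which does.

\begin{theorem}\label{thm:FAC}
$\FAC$ implies $\NDS$, and therefore $\AC_\omega$. Moreover, $\FAC$ holds if and only if the cardinals are well-quasi-ordered, that is, for every sequence $\langle\mathfrak m_n\mid n<\omega\rangle$ of cardinals there are $k<n$ with $\mathfrak m_k\leq\mathfrak m_n$.
\end{theorem}
\begin{proof}
Suppose that $\langle X_n\mid n<\omega\rangle$ witnesses the failure of $\NDS$. We may assume that every $X_n$ is Dedekind-infinite. This is automatic if $\AC_\omega$ holds, and otherwise we take the sequence from Theorem~\ref{thm:omega}. The ordinals $\aleph(X_n)$ are non-increasing, so after omitting finitely many terms they all equal one uncountable aleph $\theta$. Let $\theta_0=\theta$ and $\theta_{n+1}=\theta_n^+$. We show that the cardinals $|X_n|+\theta_n$ are pairwise incomparable.

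Let $k<n$. If $\theta_n\leq|X_k|+\theta_k$, then $\theta_n$ is the union of a set of size less than $\theta$ and a set of size at most $\theta_k$. This is impossible, so $|X_n|+\theta_n\nleq|X_k|+\theta_k$.

Suppose that $|X_k|+\theta_k\leq|X_n|+\theta_n$. The part of $X_k$ which is mapped into $\theta_n$ is well-orderable, so $|X_k|\leq|X_n|+\mu$ for some aleph $\mu<\theta$. Since $\aleph(X_n)=\theta$, we have $|X_n|=\mathfrak n+\mu$ for some cardinal $\mathfrak n$. Then
\[|X_k|\leq\mathfrak n+\mu+\mu=|X_n|,\]
a contradiction. This proves that $\FAC$ implies $\NDS$.

Under $\FAC$ we therefore have $\AC_\omega$, and there is no decreasing sequence of cardinals. Ramsey's theorem for $\omega$, which needs no choice, shows that the cardinals are well-quasi-ordered. Conversely, if they are well-quasi-ordered then $\NDS$ holds, and so does $\AC_\omega$. An infinite antichain would then have a countably infinite subset, which is impossible.
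\end{proof}

\section{Prescribing the Surjective Ordering}

Lemma~\ref{lem:weights} uses the injection in an essential way. We now show that the consequences of choice obtained above are lost when $\leq$ is replaced by $\leq^*$.

Let $\fM$ be a countable transitive model of $\ZFC$. Let $(\cZ,\leq)\in\fM$ be a partial order which is countable in $\fM$ and has a maximum $\top$. In this section $s$ and $s'$ range over the finite subsets of $\cZ$. We write $s\preceq s'$ if every member of $s$ is below or equal to some member of $s'$. A \textbf{profile} is a function $m$ on $[\cZ]^{<\omega}$, not identically zero, such that each value is $0$ or an aleph, and $s\preceq s'$ implies $m(s')\leq m(s)$.

\begin{theorem}\label{thm:model}
There is a symmetric extension $\fN$ of $\fM$, with the same alephs, containing a family $\langle A_z\mid z\in\cZ\rangle$ of sets of reals whose union is infinite and Dedekind-finite, such that the following holds in $\fN$. Let $A^s=\prod_{z\in s}A_z$, and for a profile $m$ let $B_m=\bigcup_s m(s)\times A^s$. Then:
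\begin{enumerate}
\item for every infinite set $X$ there is a profile $m$ with $X\equiv^*B_m$;
\item $|B_m|\leq^*|B_{m'}|$ if and only if $m(s)\leq m'(s)$ for all $s$.
\end{enumerate}
\end{theorem}

We add Cohen reals together with a generic binary operation on them. Placing a structure on a set of generic objects is a familiar device (see \cite{Plotkin}), and our analysis of supports follows that of the basic Cohen model by Halpern and L\'evy \cite{HL}. The purpose of the operation is to let a single parameter define all the surjections we need, which makes up for the absence of countable choice.

Let $I=\cZ\times\omega$. The \textbf{sort} $\sigma(i)$ of $i\in I$ is its first coordinate. A condition in $\PP$ is a triple $p=(K_p,c_p,f_p)$ such that:
\begin{itemize}
\item $K_p$ is a finite subset of $I$, and $c_p\colon K_p\to2^{<\omega}$;
\item $f_p\colon K_p\times K_p\to K_p^{<\omega}$;
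\item every term $k$ of $f_p(i,j)$ satisfies $\sigma(k)\leq\sigma(i)$ and $\sigma(k)\leq\sigma(j)$.
\end{itemize}
We let $q\leq p$ if $K_q\supseteq K_p$, $f_q\supseteq f_p$, and $c_q(i)\supseteq c_p(i)$ for all $i\in K_p$. The forcing is countable, so it preserves cardinals.

We say that $p$ and $q$ \textbf{agree} if $f_p$ and $f_q$ coincide on pairs from $K_p\cap K_q$, and $c_p(i)$ is comparable with $c_q(i)$ for all $i\in K_p\cap K_q$. Finitely many conditions which agree pairwise have a common extension. To obtain it, take their union and define the operation on the remaining pairs in any way which respects the third clause. The empty sequence is always an allowed value.

Let $\cG$ be the group of sort-preserving permutations of $I$, acting on $\PP$ by renaming indices. Let $G$ be generic and let $\fN$ be the symmetric extension with finite supports. From $G$ we obtain distinct reals $a_i=\bigcup\{c_p(i)\mid p\in G,\ i\in K_p\}$ and a function $f=\bigcup_{p\in G}f_p$ on $I\times I$. We define:
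\begin{itemize}
\item $a[E]=\{a_i\mid i\in E\}$ for $E\subseteq I$;
\item $A_z=a[\{z\}\times\omega]$ and $A=a[I]$;
\item $a_i*a_j=\langle a_{k_1},\dots,a_{k_n}\rangle$, where $f(i,j)=\langle k_1,\dots,k_n\rangle$.
\end{itemize}
The canonical names satisfy $\pi\dot a_i=\dot a_{\pi i}$. Hence $\{i\}$ supports $a_i$, while $\langle A_z\mid z\in\cZ\rangle$ and $*$ have empty support. We order $A$ lexicographically.

A finite set $E\subseteq I$ is \textbf{closed} if $f(i,j)\in E^{<\omega}$ for all $i,j\in E$. The intersection of two closed sets is closed. If $p\in G$ then $K_p$ is closed, so every member of $\fN$ has a closed support. For $p\in G$ and a closed $E\subseteq K_p$, let
\[\Pi(p,E)=\{\pi\in\fix(E)\mid\pi p\in G\}.\]

\begin{lemma}\label{lem:copies}
Let $p\in G$ and let $E\subseteq K_p$ be closed. Let $C\subseteq I$ be finite, and let $u\in I\setminus E$ have sort $\top$. For each $i\in K_p\setminus E$ let $b_i$ be a finite sequence of indices of sorts $\leq\sigma(i)$. Then there is $\pi\in\Pi(p,E)$ such that $\pi i\notin C$ and $f(u,\pi i)=b_i$ for all $i\in K_p\setminus E$.
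\end{lemma}
\begin{proof}
Let $r\leq p$. Extending $r$, we may assume that $K_r$ contains $C$, $u$ and the terms of every $b_i$. Choose $\pi\in\fix(E)$ which moves $K_p\setminus E$ outside $K_r$. Then $K_r\cap K_{\pi p}=E$, and since $E$ is closed, $r$ and $\pi p$ agree. Neither $f_r$ nor $f_{\pi p}$ is defined at the pairs $(u,\pi i)$ for $i\in K_p\setminus E$. So some common extension gives them the values $b_i$. The lemma follows by genericity.
\end{proof}

\begin{fact}\label{fact:points}
If a closed set $E$ supports $a_i$, then $i\in E$. Consequently $A$ is Dedekind-finite in $\fN$.
\end{fact}
\begin{proof}
Suppose that $i\notin E$, that $E$ supports $\dot x$, and that $p\in G$ forces $\dot x=\dot a_i$. We may assume $E\cup\{i\}\subseteq K_p$. By Lemma~\ref{lem:copies} there is $\pi\in\Pi(p,E)$ with $\pi i\neq i$. Then $\pi p$ forces $\dot x=\dot a_{\pi i}$, so $a_i=a_{\pi i}$, a contradiction. A closed support of a function $\omega\to A$ supports each of its values, so the range is finite.
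\end{proof}

\begin{lemma}\label{lem:meet}
If two closed sets $E_1$ and $E_2$ support $x$, then so does $E=E_1\cap E_2$.
\end{lemma}
\begin{proof}
Take names $\dot x_1,\dot x_2\in\HS$ for $x$ with supports $E_1,E_2$. Take $p\in G$ forcing $\dot x_1=\dot x_2$, with $K=K_p\supseteq E_1\cup E_2$. For $\pi\in\Pi=\Pi(p,E)$ let
\[x_\pi=(\pi\dot x_1)^G=(\pi\dot x_2)^G.\]
If two members of $\Pi$ coincide on $E_1$ or on $E_2$, then they give the same set. We show that $x_\pi=x_{\pi'}$ for all $\pi,\pi'\in\Pi$.

Assume first that $\pi[K]\cap\pi'[K]=E$. Let $r$ extend $\pi p$ and $\pi'p$. Each sort has infinitely many indices, so we can choose $\tau,\tau'\in\fix(E)$ such that:
\begin{itemize}
\item $\tau\res E_1=\pi\res E_1$, $\ \tau'\res E_1=\pi'\res E_1$ and $\tau\res E_2=\tau'\res E_2$;
\item $\tau[K\setminus E_1]$ and $\tau'[K\setminus E_1]$ are disjoint from $K_r$;
\item $\tau[K]\cap\tau'[K]=\tau[E_2]$.
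\end{itemize}
The conditions $r$ and $\tau p$ have the indices $\pi[E_1]$ in common. Since $E_1$ is closed, $\tau p$ coincides with $\pi p$ on these indices, so $r$ and $\tau p$ agree. For the same reason $r$ and $\tau'p$ agree. Since $E_2$ is closed, $\tau p$ and $\tau'p$ agree too. The three conditions have a common extension, so by genericity there are $\tau,\tau'\in\Pi$ satisfying the first clause. Then $x_\pi=x_\tau=x_{\tau'}=x_{\pi'}$.

In the general case Lemma~\ref{lem:copies} gives $\pi''\in\Pi$ such that $\pi''[K]$ meets $\pi[K]\cup\pi'[K]$ only in $E$. Then $x_\pi=x_{\pi''}=x_{\pi'}$.

The identity is in $\Pi$, so every $x_\pi$ equals $x$. The name
\[\{(q,\pi\dot y)\mid\pi\in\fix(E),\ (q_0,\dot y)\in\dot x_1,\ q\leq\pi p,\ q\leq\pi q_0\}\]
is in $\HS$ and has support $E$. Its interpretation is $\bigcup_{\pi\in\Pi}x_\pi=x$.
\end{proof}

\begin{prop}\label{prop:coding}
If a closed set $E$ supports $X$, then there is an injection from $X$ into $\Ord\times[A\setminus a[E]]^{<\omega}$ which is supported by $E$.
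\end{prop}
\begin{proof}
Choose an ordinal $\eta$ such that whenever a finite set supports some $x\in X$, this is witnessed by a name of rank less than $\eta$. Consider the pairs $(\dot y,\langle i_1,\dots,i_n\rangle)$ in which $\dot y\in\HS$ has rank less than $\eta$, the $i_k$ are distinct members of $I\setminus E$, and $E\cup\{i_1,\dots,i_n\}$ supports $\dot y$. The group $\fix(E)$ acts on these pairs. Enumerate the orbits in $\fM$ as $\langle O_\alpha\mid\alpha<\delta\rangle$, and let
\[R_\alpha=\{(\langle a_{i_1},\dots,a_{i_n}\rangle,\dot y^G)\mid(\dot y,\langle i_1,\dots,i_n\rangle)\in O_\alpha\}.\]
The canonical name of $\langle R_\alpha\mid\alpha<\delta\rangle$ is in $\HS$ and has support $E$. Within one orbit the sequence of indices determines the name, so each $R_\alpha$ is a function.

Let $x\in X$, and let $E'\subseteq I\setminus E$ be finite. Then $E\cup E'$ supports $x$ if and only if some $R_\alpha$ maps the increasing enumeration of $a[E']$ to $x$. Whether $E\cup E'$ is closed can be read from $a[E]\cup a[E']$ and $*$. By Lemma~\ref{lem:meet} there is a least $E'$ with both properties. Let $e(x)=a[E']$, and let $\alpha(x)$ be the least corresponding $\alpha$. The map $x\mapsto(\alpha(x),e(x))$ is injective, and we have defined it in $\fN$ from parameters supported by $E$.
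\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
By Fact~\ref{fact:points} it remains to prove (1) and (2).

(1) Let $E$ be a closed support of $X$, and let $x\mapsto(\alpha(x),e(x))$ be the injection from Proposition~\ref{prop:coding}. Let $X_{\alpha,s}$ be the set of those $e(x)$ for which $\alpha(x)=\alpha$ and $\{z\mid e(x)\cap A_z\neq\varnothing\}=s$. Each $X_{\alpha,s}$ is supported by $E$, and $X$ is in bijection with their disjoint union. Let $N(s)=\{\alpha\mid X_{\alpha,s}\neq\varnothing\}$, and put
\[W_s=\prod_{z\in s}\Bigl(\bigcup_{z'\leq z}A_{z'}\Bigr)^{<\omega},\qquad U_s=\omega\times\bigcup_{s'\preceq s}A^{s'}.\]
Fix $u\in I\setminus E$ of sort $\top$. Fix also in $\fM$ a well-ordering of $\cZ$, and an enumeration of $\omega\times[\cZ]^{<\omega}$ in which each pair occurs infinitely often. For $s\neq\varnothing$ and $\alpha\in N(s)$ we define four partial surjections.

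\emph{From $X_{\alpha,s}$ onto $W_s$.} Send $e$ to $\langle a_u*\min(e\cap A_z)\mid z\in s\rangle$. To see that this is onto, take $a[E']\in X_{\alpha,s}$. Take $p\in G$ with $E\cup E'\subseteq K_p$ which forces this membership, using a name for $X_{\alpha,s}$ with support $E$. By the symmetry lemma $a[\pi[E']]\in X_{\alpha,s}$ for all $\pi\in\Pi(p,E)$. Given $w\in W_s$, Lemma~\ref{lem:copies} provides such a $\pi$ with $a_u*a_{\pi i}=w(\sigma(i))$ for all $i\in E'$. Then $a[\pi[E']]$ is sent to $w$.

\emph{From $W_s$ onto $X_{\alpha,s}$.} Send $w$ to the set of all reals occurring in it, whenever this set belongs to $X_{\alpha,s}$.

\emph{From $U_s$ onto $W_s$.} For $t\in A^s$, send $(0,t)$ to $\langle a_u*t(z)\mid z\in s\rangle$. This is onto by Lemma~\ref{lem:copies}.

\emph{From $W_s$ onto $U_s$.} Concatenate the coordinates of $w$. If the result has length $n$, let $(k,s')$ be the $n$-th pair in our enumeration. Send $w$ to $(k,t)$, where $t\in A^{s'}$ assigns to each $z'\in s'$ the first term of the concatenation lying in $A_{z'}$, provided that all these terms exist. To obtain a given $(k,t)\in U_s$, place each $t(z')$ in a coordinate $z\geq z'$, using one arbitrary term if $t$ is empty. Then repeat a term until the length is as required.

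These maps are defined uniformly in $\alpha$ and $s$ from fixed parameters, so we can combine them in $\fN$ without any choice. Since $X_{\alpha,\varnothing}=\{\varnothing\}$ for $\alpha\in N(\varnothing)$, we obtain
\[X\equiv^*N(\varnothing)\sqcup\bigsqcup_{s\neq\varnothing}N(s)\times U_s.\]
The set $U_\varnothing$ is countably infinite, and replacing the first summand by $N(\varnothing)\times U_\varnothing$ does not change the cardinality of the right side. This is clear if $N(\varnothing)$ is infinite. Otherwise some other summand is non-empty, because $X$ is infinite, and that summand contains a copy of $\omega$. Therefore
\[X\equiv^*\bigsqcup_sN(s)\times U_s\equiv^*\bigsqcup_{s'}\Bigl(\bigsqcup_{s\succeq s'}N(s)\times\omega\Bigr)\times A^{s'}.\]
The sets in parentheses are uniformly well-ordered. Let $m(s')$ be their cardinalities, and note that $m$ is a profile. There is in $\fM$ a function assigning to each ordinal, up to any given bound, a bijection with its cardinal. So the last set is in bijection with $B_m$ in $\fN$.

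(2) If $m\leq m'$ pointwise then $B_m\subseteq B_{m'}$. Conversely, let $g\in\fN$ map a subset of $B_{m'}$ onto $B_m$, and let $E$ be a closed support of $g$. Fix $s$ with $m(s)\neq0$, and fix $t\in A^s$ with no value in $a[E]$.

Suppose that $g(\beta,t')=(\alpha,t)$, where $t'\in A^{s'}$. Take a closed $K\supseteq E$ with $\rng t'\subseteq a[K]$, and let
\[E'=E\cup\{k\in K\mid\sigma(k)\leq z\text{ for some }z\in s'\}.\]
By the third clause in the definition of $\PP$, the set $E'$ is closed. It supports $g$ and $t'$, so it supports every value of $t$. By Fact~\ref{fact:points} these values lie in $a[E'\setminus E]$. Hence $s\preceq s'$, and $\beta<m'(s')\leq m'(s)$.

We have shown that $m(s)\times\{t\}$ is the image under $g$ of a subset of $m'(s)\times\bigcup_{s'}A^{s'}$. In particular $m'(s)\neq0$. In $\fM[G]$ the second factor is countable, and cardinals are preserved, so $m(s)\leq m'(s)$.
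\end{proof}

\begin{cor}\label{cor:surjective}
If $\ZF$ is consistent, then each of the following is consistent with $\ZF$ and the existence of an infinite Dedekind-finite set of reals:
\begin{enumerate}
\item $\WF^*+\FAC^*$;
\item $\WF^*+\lnot\FAC^*$.
\end{enumerate}
\end{cor}
\begin{proof}
In $\fN$, the cardinals modulo $\equiv^*$ are ordered like the natural numbers followed by the profiles, the latter being compared pointwise. So it is enough to examine the profiles.

(1) Let $\cZ=\{\top\}$. A profile is then a pair of ordinals. The pointwise order on pairs of ordinals is well-founded. In an antichain the second coordinate decreases as the first increases, so every antichain is finite.

(2) Let $\cZ$ be Rado's order \cite{Rado} with a maximum added. Rado's order consists of the pairs $(i,j)$ with $i<j<\omega$, where $(i,j)\leq(k,l)$ if either $i=k$ and $j\leq l$, or $j<k$. It is a well-quasi-order, so by Higman's theorem \cite{Higman} its finite subsets, and those of $\cZ$, are well-quasi-ordered by $\preceq$.

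Suppose that $m_0>m_1>\cdots$ is a sequence of profiles in $\fM[G]$. Choose $s_n$ with $m_{n+1}(s_n)<m_n(s_n)$. There is an infinite set of indices on which $k<n$ implies $s_k\preceq s_n$, and for such $k<n$,
\[m_n(s_n)\leq m_n(s_k)\leq m_{k+1}(s_k)<m_k(s_k).\]
This is impossible. So the profiles are well-founded in $\fM[G]$, and every non-empty set of profiles in $\fN$ has a minimal member.

Finally, let $Q_k$ be the downward closure of $\{(k,l)\mid l>k\}$. None of these sets contains another. Let $m_k(s)=\aleph_0$ if $s\subseteq Q_k$, and $m_k(s)=0$ otherwise. These profiles form an infinite antichain.
\end{proof}

\section{Extensions of the Theorems}

We first show that the measurable cardinal in Corollary~\ref{cor:ACWO} plays no role in permutation models. As usual, such a model is given by a group of permutations of a set of atoms and a normal filter of subgroups, inside a model of $\ZFA$ with the axiom of choice (see \cite[Chapter~4]{Jech73}). The proofs of Lemmas~\ref{lem:weights} and~\ref{lem:small} are valid in $\ZFA$.

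\begin{theorem}
If $\ACWO$ fails in a permutation model $\fN$, then $\power(\omega)$ embeds into the cardinals of $\fN$. Hence every permutation model of $\NDS$ satisfies $\ACWO$.
\end{theorem}
\begin{proof}
We argue in the surrounding model, where choice holds. Let $\langle A_\alpha\mid\alpha<\kappa\rangle$ witness the failure of $\ACWO$ in $\fN$, and let $H$ be the stabilizer of this sequence. For $x\in\fN$ let $H_x=\{\pi\in H\mid\pi x=x\}$. Write $x\sqsubseteq y$ if $H_{\pi y}\subseteq H_x$ for some $\pi\in H$. This is a preorder in which members of the same $H$-orbit are equivalent. It is directed, since $x,y\sqsubseteq(x,y)$. It has a cofinal set, since $H$ has only a set of subgroups.

There is no greatest element. If $y$ were greatest, then $H_y$ would fix a point in every $H$-orbit, and hence in every $A_\alpha$. A function choosing such points would belong to $\fN$.

So the least size $\lambda$ of a cofinal set is infinite. Enumerate such a set in order type $\lambda$, and delete every term which is $\sqsubseteq$ an earlier term. What remains is a cofinal sequence $\langle y_\xi\mid\xi<\lambda\rangle$ in which $y_{\xi'}\sqsubseteq y_\xi$ implies $\xi'\leq\xi$. By directedness the terms above any given $y_\eta$ are cofinal, so there are $\lambda$ of them. By a recursion of length $\lambda$ we can therefore pick distinct ordinals $\xi(\eta,n)$, for $\eta<\lambda$ and $n<\omega$, with $y_\eta\sqsubseteq y_{\xi(\eta,n)}$. Let $S_n=\{\xi(\eta,n)\mid\eta<\lambda\}$.

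Let $T=\{(\xi,\pi y_\xi)\mid\xi<\lambda,\ \pi\in H\}$, and let $h$ be the first projection. Both are fixed by $H$, so they belong to $\fN$, as does the pure set $\langle S_n\mid n<\omega\rangle$. Let $F\colon T\to T$ be in $\fN$, and let $n<\omega$. There are $\xi\in S_n$ and $\pi\in H$ with $H_{\pi y_\xi}\subseteq H_F$. Put $t=(\xi,\pi y_\xi)$ and $\xi'=h(F(t))$. The group $H_{\pi y_\xi}$ fixes $F$ and $t$, so it fixes $F(t)$. Thus $y_{\xi'}\sqsubseteq y_\xi$, and $h(F(t))\leq h(t)$. So no $S_n$ is $h$-small in $\fN$, and Lemma~\ref{lem:small} applies.
\end{proof}

We end with the principles $\WF^x_{yk}$ of Blass and Kulshreshtha \cite[Definition~4.1]{BK}. Each says that a descent must stop. The letter $x\in\{i,s\}$ tells whether the descent is in $\leq$ or in $\leq^*$. The letter $y\in\{i,s,b\}$ tells whether stopping means that the upper cardinal is $\leq$, $\leq^*$ or equal to the lower one. For $k=1$ the principle asserts the existence of minimal members. For $k=2,3,4$ it concerns sequences of cardinals, sequences of sets, and sequences of sets with specified maps, respectively. The principles become weaker as $k$ grows. It is shown in \cite{BK} that, for fixed $x$ and $y$, the forms $k=2,3,4$ are equivalent under $\AC_\omega$, and all four forms are equivalent under $\DC$.

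\begin{theorem}
Assume that $\ZF$ is consistent. Then $\WF^x_{yk}$ implies $\AC_\omega$ over $\ZF$ if and only if $y\neq s$. For fixed $x$ and $y\neq s$, the forms $k=2,3,4$ are equivalent in $\ZF$, and the form $k=1$ is equivalent to any of them together with $\DC$.
\end{theorem}
\begin{proof}
Every form with $y=s$ follows from $\WF^*$, so by Corollary~\ref{cor:surjective} it does not imply $\AC_\omega$.

Let $y\neq s$, and suppose that $\AC_\omega$ fails. The proof of Theorem~\ref{thm:omega} gives sets $Y_0\supseteq Y_1\supseteq\cdots$ of strictly decreasing cardinalities which have a common point $d$. The inclusions form a sequence of injections. The maps $Y_n\to Y_{n+1}$ which fix $Y_{n+1}$ and send everything else to $d$ form a sequence of surjections. So $\WF^x_{y4}$ fails for both values of $x$, and with it the stronger forms. The remaining statements follow from the equivalences quoted above and from Theorem~\ref{thm:DC}, since $\WF^x_{y1}$ implies $\WF$ when $y\neq s$.
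\end{proof}

We leave open whether $\ZF$ alone proves that $\NDS$ implies $\ACWO$, or even $\DC$. By Corollary~\ref{cor:ACWO}, a model in which either implication fails contains a measurable cardinal.

\end{document}
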